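\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Si}{\Sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\fie}{\varphi}
\newcommand{\tS}{\widetilde S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{section}

\begin{document}
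\title[Bicanonical maps of degree greater than 2]{Surfaces with $p_g=0$ and bicanonical map of degree greater than 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a minimal complex surface of general type with $p_g=0$ and $K^2_S\ge3$. It is shown, with no assumption on base points, that the bicanonical map of $S$ has degree 1, 2 or 4. In the last case it is a $\Z_2^2$-cover of a del Pezzo surface, and $S$ belongs to one of seven irreducible families, the closures of the families of Burniat, extended Burniat and Keum--Naie surfaces. This settles the case left open in the description of the regular surfaces of general type with non birational bicanonical map.
\end{abstract}
\maketitle

\section{Introduction}
The bicanonical map $\fie$ of a minimal surface of general type $S$ is not birational if $S$ has a pencil of curves of genus 2. The problem of finding all the other exceptions goes back to Du Val and Bombieri. For regular surfaces with $p_g>0$ it has been solved by the work of many authors, concluded by Borrelli \cite{Bo}.

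Let $p_g=0$. If $K^2\le2$, then $h^0(2K)\le 3$ and $\fie$ is never birational, so one assumes $K^2\ge3$. If $\deg\fie=2$, then the image is either rational or an Enriques sextic (\cite{X3}, \cite{MP3}). In the first case $S$ is one of the double planes of Du Val (\cite{Bo}). The surfaces of the second kind were constructed and classified by Mendes Lopes and Pardini in \cite{MP5}.

For $\deg\fie>2$ only partial results were known. One has $\deg\fie\le5$ (\cite{ML}), and $\deg\fie\le2$ if $K^2\ge7$ (\cite{MP1}). If $|2K|$ is free, then the degree is neither 3 nor 5 (\cite{ML}, \cite{MP6}). A surface with $\deg\fie=4$ is known to be a Burniat surface if $K^2=6$ (\cite{MP2}), if $K^2=5$ and the image is smooth (\cite{Zh}), and if $K^2=4$, the image is smooth and $|2K|$ is free (\cite{Sh}). The existence of maps of degree 5 and the description of the case $K^2=5$, $\deg\fie=4$ are Questions 2 and 4 of \cite{MP4}. Here the case $\deg\fie>2$ is settled completely.

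\begin{thm}\label{main1}
Let $S$ be a minimal surface of general type with $p_g(S)=0$ and $K_S^2\ge3$. Then the bicanonical map of $S$ has degree $1$, $2$ or $4$. If the degree is $4$, then $|2K_S|$ is free and the bicanonical map of the canonical model is a $\Z_2^2$-cover of a del Pezzo surface of degree $K^2_S$.
\end{thm}

\begin{thm}\label{main2}
In the moduli space of surfaces with $p_g=0$ and $K^2\ge 3$, the locus where the bicanonical map has degree $4$ is the union of the closures of the following seven irreducible families. Here $n$ is the number of nodes of the bicanonical image of a general member.
\begin{center}\upshape
\begin{tabular}{l|c|c|c}
family & $K^2$ & $n$ & dimension\\ \hline
Burniat & 6&0&4\\
Burniat & 5&0&3\\
non nodal Burniat & 4&0&2\\
extended Burniat & 4&1&3\\
Keum--Naie & 4&4&6\\
extended Burniat & 3&3&4\\
Keum--Naie & 3&4&5
\end{tabular}
\end{center}
\end{thm}

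These families are known (\cite{MP2}, \cite{MP5}, \cite{BC1}, \cite{BC2}, \cite{BC3}); what is new is that the list is complete. The closures of the first five are connected components of the moduli space, so for $K^2\ge4$ the property $\deg\fie=4$ is invariant under deformation. By \cite{MP5} this is false for $K^2=3$. Together with the results quoted above one obtains:

\begin{cor}\label{regular}
Let $S$ be a minimal surface of general type with $q(S)=0$, $K_S^2\ge3$ and no pencil of curves of genus $2$. The bicanonical map of $S$ fails to be birational if and only if one of the following holds:
\begin{enumerate}
\item $S$ is the minimal model of a Du Val double plane, as defined in \cite{Bo};
\item $p_g(S)=1$ and $\fie$ has degree $2$ onto a K3 surface;
\item $p_g(S)=0$, $K^2_S=3$ and $S$ belongs to the $6$-dimensional family of \cite{MP5}.
\end{enumerate}
\end{cor}
We do not attempt to divide the Du Val double planes into families.

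\smallskip
The proofs rest on two observations. First, when the general bicanonical curve is smooth, the direct image of $\OO(K_S)$ has a trace zero part $W$ which is, up to a twist, an Ulrich sheaf in the sense of \cite{ES}. In particular $W$ is semistable. Second, multiplication in the canonical ring gives a cubic form on $W$. On a del Pezzo surface the invariants of this form are sections of line bundles of degree 0, and this forces a quadruple cover to be Galois. On a quadric we obtain a family of cubic surfaces, from which $S$ is recovered by means of the Sylvester pentahedron. The description of the fibres of a cover by trace zero forms is in the spirit of \cite{CE}. Section~\ref{cones} uses instead the method of irregular double covers of \cite{X3}, \cite{ML} and \cite{MP2}.

\smallskip
The paper is organized as follows. In Section~\ref{ulrich} we construct $W$ and deduce that the bicanonical image is a surface of minimal degree or a del Pezzo surface. Surfaces of minimal degree are excluded in Sections~\ref{cones} and~\ref{quadric}. Triple and quadruple covers of del Pezzo surfaces are studied in Sections~\ref{triple} and~\ref{quadruple}, which complete the proof of Theorem~\ref{main1}. In Section~\ref{families} we prove Theorem~\ref{main2} and Corollary~\ref{regular}.

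\medskip\noindent{\bf Notation and conventions:}
The ground field is $\C$, and $\equiv$ denotes linear equivalence. Pull backs are often omitted from the notation. A del Pezzo surface is a surface $\Si$ with rational double points and $-K_\Si$ ample. Its smooth locus is $\Si^0$ and its group of Weil divisor classes is $\Cl(\Si)$. A root on its minimal resolution $Y$ is a class $\al$ with $\al^2=-2$ and $\al K_Y=0$. Our reference for these surfaces and for cubic forms is \cite{Do}. A cubic form and its symmetric trilinear form are denoted by the same letter.

\section{The bicanonical image and an Ulrich sheaf}\label{ulrich}

\noindent{\bf Set--up:} $S$ is a minimal surface of general type with $p_g=q=0$, canonical class $K$ and $d:=K^2\ge3$, and $X$ is its canonical model. The bicanonical map $\fie$ has degree $m$ onto a surface of degree $\delta\ge d-1$ in $\pp^d$ (cf. \cite{X1}). {\em We assume throughout that $m\ge3$.}

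We use the following known facts.
\begin{itemize}
\item[(A)] $S$ has no fibration of genus 2 (\cite[Thm. 2.2]{X2}).
\item[(B)] $|2K|$ is free if $d\ge5$ (\cite{Re}) and has no fixed component if $d=4$ (\cite{La}). If it is free, then $\delta\ge d$ (\cite[Thm. 2.1]{ML}).
\item[(C)] $3K_X$ is very ample (\cite{CFHR}).
\item[(D)] If $d=3$, then $S$ has no irregular \'etale cover (\cite[Thm. 1.2]{MP7}).
\end{itemize}

\begin{lem}\label{pencil}
Let $F$ be the general member of a pencil of irreducible curves on $S$. Then $F$ has geometric genus $\ge3$ and $KF\ge3$. If $KF=3$, then $F^2=1$ and $F$ is smooth of genus $3$.
\end{lem}
\begin{proof}
A pencil of geometric genus 2 with a base point would have $KF\le1\le F^2$, against the index theorem. So by (A) the genus is $\ge3$ and $KF+F^2\ge4$. Since $dF^2\le(KF)^2$, we only have to exclude the case $KF=F^2=d=3$. There $\tau:=F-K$ is a nonzero torsion class with $h^0(K+\tau)\ge2$. Hence $h^1(K+\tau)>0$, contradicting (D).
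\end{proof}

\begin{lem}\label{fixed}
The system $|2K|$ has no fixed component. In particular, no $-2$-curve passes through a base point.
\end{lem}
\begin{proof}
By (B) we may assume $d=3$. Suppose that a $-2$-curve is fixed and let $Z$ be the fundamental cycle containing it. We apply the method of \cite{Re}. As $H^1(2K-Z)\ne0$, there is a non split extension of $\OO(K-Z)$ by $\OO$, with $c_1^2=1>0=4c_2$. Bogomolov's theorem gives an effective divisor $C\neq0$ with $K(K-2C)>0$ and $C(K-Z-C)\le0$. If $KC=0$, then $ZC\le0$ and $C^2<0$, which is impossible. So $KC=1$, $C^2\le-1$ and $ZC\ge1-C^2$. Then $(C+Z)^2\ge1$ and $K(C+Z)=1$, against the index theorem.

Hence, if there is a fixed part, the moving part $M$ has $KM\le5$. Thus $3\delta\le M^2\le8$ and the image is a quadric. But then $M$ contains the sum of two moving curves, and $KM\ge6$ by Lemma~\ref{pencil}.
\end{proof}

Let $\Si$ be the normalization of the bicanonical image, $H$ its hyperplane class and $g$ the genus of a general curve $\Ga\in|H|$.

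\begin{lem}\label{beil}
Let $\cW$ be a bounded complex of coherent sheaves on $\Si$ whose cohomology sheaves in nonzero degree are torsion. If $R\Ga(\cW)=R\Ga(\cW(-H))=0$, then $\cW$ is isomorphic to a reflexive sheaf $W$, and $H^1(W(kH))=0$ for all $k$. The bundle $W|_\Ga$ is semistable of slope $g-1$.
\end{lem}
\begin{proof}
Let $\pi\colon\Si\to\pp^2$ be a finite map with $\pi^*\OO(1)=H$. By Beilinson's theorem \cite{Bei}, $\pi_*\cW$ is a direct sum of shifts of $\OO(-1)$. The torsion hypothesis leaves only degree 0, and the first assertions follow. The bundle $W|_\Ga$ has no cohomology, which gives the last one by Riemann--Roch.
\end{proof}

Let $\tS\to S$ be the minimal resolution of the base points and $\psi\colon\tS\to\Si$ the induced morphism. Put $E:=K_{\tS}-K$ and let $e$ be the section defining this effective exceptional divisor. If the general bicanonical curve is smooth, then all the base points, including the infinitely near ones, are simple. Hence
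\begin{equation}\label{basic}
2K\equiv H+E,\qquad 3K\equiv K_{\tS}+H.
\end{equation}

\begin{prop}\label{W}
Assume that the general bicanonical curve is smooth. Then $g=\delta-d+1$, and the map $\psi_*\OO(K)\to\omega_\Si$, $u\mapsto\Tr(eu)$, is surjective. Its kernel $W$ has rank $m-1$ and satisfies the assumptions of Lemma~\ref{beil}.
\end{prop}
\begin{proof}
We claim that $\OO_\Si$ and $\OO_\Si(H)$ have no higher cohomology. If $\fie$ is a morphism, this holds because $\OO_\Si$ is a direct summand of the direct image of $\OO_X$. Otherwise $\delta<4d/3\le2d-2$, so $\OO_\Ga(H)$ is non special by Clifford's theorem. Since $q(S)=0$ we have $H^1(\OO_\Si)=0$, so $g=\delta-d+1$ and $K_\Si H=\delta-2d<0$. Hence $H^2(\OO_\Si)=0$ and the claim follows. In both cases $\chi(\OO_\Ga(H))=d$, which is the formula for $g$.

Define $\cW$ by the distinguished triangle $\cW\to R\psi_*\OO(K)\to\omega_\Si$. The map $H^i(\tS,K-jH)\to H^i(\omega_\Si(-jH))$ is dual to the natural map $H^{2-i}(\Si,jH)\to H^{2-i}(\tS,jH+E)$. For $j=0$ the target of the latter is $H^{2-i}(\OO_S)$, and for $j=1$ it is $H^{2-i}(S,2K)$. By the claim the map is an isomorphism in both cases. So Lemma~\ref{beil} applies to $\cW$.
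\end{proof}

By \eqref{basic} we can define a cubic form
$$c\colon S^3W\to\omega_\Si(H),\qquad c(u,v,w):=\Tr(uvw).$$
At a general point $P\in\Si$, let $s_1,\dots,s_m$ be the evaluations at the points above $P$. Then
\begin{equation}\label{generic}
W_P=\Big\{\sum\varepsilon_is_i=0\Big\}\subset\C^m,\qquad c=\sum\kappa_is_i^3,
\end{equation}
where all the constants $\varepsilon_i,\kappa_i$ are nonzero. Any $m-1$ of the $s_i$ are independent on $W_P$. In particular $c\ne0$, since $m\ge3$.

\begin{prop}\label{image}
One of the following holds:
\begin{enumerate}
\item $d\le4$ and $\delta=d-1$;
\item the image is an anticanonically embedded del Pezzo surface of degree $d$, the general bicanonical curve is smooth, and $m=3$ or $4$.
\end{enumerate}
\end{prop}
\begin{proof}
By (B) we may assume $\delta\ge d$. Suppose that the general bicanonical curve is smooth. Then $S^3W|_\Ga$ is semistable of slope $3g-3$ and has a nonzero map to $\omega_\Ga$. Hence $g\le1$, namely $\delta=d$. If the general curve is singular, then $d\le4$ and $m\delta\le4d-4$. So $d=\delta=4$ and $m=3$, and $\tS$ is the blow up of one point, with $H\equiv2(K-E)$.

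In both cases the image is linearly normal of degree $d$ in $\pp^d$ and is not an elliptic cone. So it is a del Pezzo surface (\cite[Thm. 8]{Na}). In the second case, by pushing forward we find that $3K_Y$ is divisible by 2 on its minimal resolution $Y$. This is absurd, as $Y$ contains a $-1$-curve.
\end{proof}

\section{Images of minimal degree: cones and the cubic scroll}\label{cones}

\begin{lem}\label{double}
Let $L$ be a nontrivial line bundle on $S$ with $2L\equiv D$, where $D$ is reduced or zero. Then $\vol(K+L)\ge8(h^1(K+L)-1)$. If $D=0$ and $h^1(K+L)>0$, then $\Pic(S)$ contains $\Z_2^3$.
\end{lem}
\begin{proof}
This is a variant of \cite[\S2]{MP2}. The minimal model $T$ of the double cover has $q(T)\ge h^1(K+L)$ and $K_T^2\le2\vol(K+L)$. Assume $q(T)>0$. By De Franchis' theorem, the Albanese fibration of $T$ has base of genus $q(T)$ and is obtained from a pencil on $S$ by a double cover of $\pp^1$. The fibres have genus $\ge3$ by Lemma~\ref{pencil}, so $K_T^2\ge16(q(T)-1)$ by Arakelov's inequality. If $D=0$, the pencil on $S$ is a fibration with at least four fibres divisible by 2, and the differences of their halves generate $\Z_2^3$.
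\end{proof}

\begin{prop}\label{nocone}
If $\delta=d-1$, then $\Si$ is a smooth quadric.
\end{prop}
\begin{proof}
Otherwise $\Si$ is a quadric cone or a cubic scroll in $\pp^4$, possibly a cone. Let $|F|$ be the moving part of the pull back of the ruling. Then $2K-2F$ is effective, so $KF\le d$. By Lemma~\ref{pencil} the general $F$ is irreducible and $KF\ge 3$. As $F$ maps onto a line, $h^0(2K-F)=d-1$. Write $2K-2F\equiv D+2D'$, with $D$ reduced and $D'\ge0$, and set $L:=K-F-D'$. This bundle is nontrivial because $p_g=0$.

\smallskip\noindent{\bf Case 1:} $KF=d$. Then $D$ and $D'$ consist of $-2$-curves, and the even divisor $D$ is a disjoint union of $k\geq 0$ of them. So $\chi(K+L)=1-k/4$ and $\vol(K+L)=d$. The induced double cover of $X$ is \'etale in codimension 1, hence it has canonical singularities. Since 2-forms extend over these, $h^0(K+L)=h^0(K+L+D')=d-1$. Therefore $h^1(K+L)=d-2+k/4$. Lemma~\ref{double} gives $d=3$ and $k=0$, contradicting (D).

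\smallskip\noindent{\bf Case 2:} $d=4$ and $KF=3$. Since $2K-3F$ is not effective, $\Si$ is not a cone. Set $M:=2K-F$. Two rulings are disjoint, so $H^0(2K)=H^0(M)\cdot H^0(F)$. Hence $M$ is nef by Lemma~\ref{fixed}, and the base point $p$ of $|F|$ is a base point of $|2K|$. We have $M^2=KM=5$ and $h^1(M)=2$, while $h^1(M-D')\le1$ by Lemma~\ref{double}. Thus $H^1(M|_{D'})\neq0$, and there is a curve $0<C\le D'$ with $MC\le KC+C^2$ (cf. \cite[\S 2]{CFHR}). As $KC\le1$, this forces $KC=1$, $C^2=-1$ and $MC=0$. By the index theorem $K-F-C$ is numerically trivial, so $D=0$ and $D'=C$. Since $h^0(K+L)=h^0(F+C)\ge2$, Lemma~\ref{double} gives seven classes $\tau$ of order 2.

Choose $C_\tau\in|K+\tau|$ and let $F$ be general. Since $F$ is nef and big, the classes $\tau|_F$ are distinct. So the pencil of degree 6 cut by $|2K|$ on $F$ has seven distinct members $2C_\tau|_F$ divisible by 2. Its fixed part must then be divisible by 2, since otherwise there would be at most one such member. The fixed part contains $p$, so $m=4$. The resulting map $F\to\pp^1$ has ramification of degree $\ge14$, while the Hurwitz formula gives 12.
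\end{proof}

\section{Images of minimal degree: the smooth quadric}\label{quadric}

In this section we assume that $d=3$ and $\Si=\pp^1\times\pp^1$, and we derive a contradiction. By Lemmas~\ref{pencil} and~\ref{fixed}, $2K\equiv F_1+F_2$, where $|F_i|$ is a pencil of genus 3 with one simple base point $p_i$, giving the $i$-th projection.

Points of $\Si$ are represented by pairs $(x,y)$ of nonzero vectors of $\C^2$. A bundle on $\Si$ without intermediate cohomology is a sum of line bundles. So a sheaf as in Lemma~\ref{beil} has the form
$$W=A\otimes\OO(-1,0)\ \oplus\ B\otimes\OO(0,-1)$$
for some vector spaces $A$, $B$. A map $S^3W\to\OO(-1,-1)$ is then a family of cubic forms $c_x+c_y$ on $A\oplus B$. Here $c_x$ has bidegree $(2,1)$ and is linear in $x$, and $c_y$ has bidegree $(1,2)$ and is linear in $y$. We denote by $\zeta$ a root of $\zeta^2-\zeta+1$.

\begin{lem}
The points $p_1$ and $p_2$ are distinct.
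\end{lem}
\begin{proof}
Otherwise $E$ is irreducible, $H\equiv2K-2E$, and $\psi$ maps $E$ isomorphically onto a smooth conic $\De=\{z(x,y)=0\}$. Trivialize $K|_E$ and define $\cW$ by the triangle
$$\cW\to R\psi_*\OO(K)\oplus\OO_\Si\to\omega_\Si\oplus\OO_\De,\qquad(u,f)\mapsto(\Tr(eu),\,u|_E-f|_\De).$$
Clearly $R\Ga(\cW)=0$. The cohomology of $K-H$ is dual to that of $2K-E$, which has $h^0=4$, $h^1=1$ and $h^2=0$. Hence the maps $H^2(K-H)\to H^2(\omega_\Si(-H))$ and $H^1(K-H)\to H^1(\OO_\De(-H))$ are isomorphisms, the latter being dual to the coboundary $H^0(\OO_E)\to H^1(2K-E)$. So Lemma~\ref{beil} applies, and $\cW=W$ is the sheaf of pairs $(u,f)$ with $\Tr(eu)=0$ and $u|_E=f|_\De$.

Since $3K\equiv K_{\tS}+H+E$, the trace of $u_1u_2u_3$ has at most a simple pole on $\De$, with residue a fixed nonzero multiple of $u_1u_2u_3|_E$. So for a suitable constant $\kappa$ the expression $f_1f_2f_3/z-\kappa\Tr(u_1u_2u_3)$ defines a cubic form $c\colon S^3W\to\OO(-1,-1)$. Set $s(u,f):=f$ and $w:=(0,z)\in H^0(W(H))$. Then $c(w,\cdot,\cdot)=s\otimes s$ and $s(w)=z$.

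Write $w=a_y+b_x$ and $s=s_x+s_y$, with $a_y\in A$, $b_x\in B$, $s_x\in A^*$, $s_y\in B^*$. Set $\al(x,y):=s_x(a_y)$ and $\beta(x,y):=s_y(b_x)$. We get $c_x(a_y,a_y,b_x)=\al^2$, $c_y(a_y,b_x,b_x)=\beta^2$ and
$$c_x(a_y,a_{y'},b_{x'})+c_y(a_{y'},b_x,b_{x'})=\al(x,y')\beta(x',y).$$
Taking $(x',y')=(x,y)$ gives $\al=\zeta\beta$. As $\al+\beta=z$, the form $\beta$ is non degenerate. Now antisymmetrize the displayed identity both in $x,x'$ and in $y,y'$. The left hand side gives 0 and the right hand side a nonzero multiple of $\det\beta$, a contradiction.
\end{proof}

Thus $m=F_1F_2=5$ and Proposition~\ref{W} applies. The spaces $A$ and $B$ have dimension 2: they consist of the sections of $K+F_1$ vanishing at $p_1$ and of the sections of $K+F_2$ vanishing at $p_2$. The exceptional curves $E_1$, $E_2$ map isomorphically onto lines $\ell_1=\{y=y^0\}$ and $\ell_2=\{x=x^0\}$, which meet at a point $P_0$. A curve $C$ with $KC>0$ contracted by $\psi$ satisfies $(E_1+E_2)C=2KC$ and $E_iC\le1$. Hence $KC=1$, and $C$ meets both $E_i$ and is mapped to $P_0$.

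\begin{lem}\label{line}
Let $s\colon W|_{\ell_1}\to\OO_{\ell_1}$ be given by restriction to $E_1$. There is a nowhere vanishing section $w$ of $W(H)|_{\ell_1}$ such that $\partial_wc=s^2$.
\end{lem}
\begin{proof}
Choose $a'\in H^0(K+F_1)$ with $a'(p_1)\neq0$, and a nonzero $\xi_2\in H^0(F_2)$ with $\xi_2(p_1)=0$. The section $\xi_2a'$ of $3K$ vanishes at $p_1$ and $p_2$, so it gives a section $w$ of $K+H$. It lies in $W(H)$ because $H^0(\omega_\Si(H))=0$. If $t$ and $e_1$ are equations of $\ell_1$ and $E_1$, then $c(w,u,v)=t\Tr(a'uv/e_1)$. Taking residues, we see that on $\ell_1$ this is a nonzero constant times $s(u)s(v)$. We rescale $w$ accordingly.

If $w$ vanishes at a point of $\ell_1$, then $\xi_2a'=\xi_2a+\xi_1b$ with $a\in A$, $b\in B$ and $\xi_1\in H^0(F_1)$. Consider the nonzero rational 2-form $(a'-a)/\xi_1=b/\xi_2$ on $X$. It has a pole, since $p_g=0$. Every polar curve is contracted by $\psi$, so it passes through $p_1$ and $p_2$. As $\{\xi_i=0\}$ is smooth at $p_i$, there is only one polar curve $C$ and the pole is simple. The residue is a section of $\omega_C$ which vanishes at $p_2$ and not at $p_1$. But by (C) the curve $C$ is a twisted cubic or a plane cubic, so there is no such section.
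\end{proof}

Denote by $\cP$ and $\cQ$ the spaces of forms $\{c_x\}$ and $\{c_y\}$.

\begin{lem}\label{rank}
\begin{enumerate}
\item Let $P\neq P_0$. The vectors $v\in W_P$ such that $\partial_vc$ has rank $\le1$ span a space of dimension $\le1$, which is zero if $P\notin\ell_1\cup\ell_2$.
\item $\cP$ and $\cQ$ have dimension $2$. A subgroup $\C^*\subset GL(A)\times GL(B)$ that preserves both of them acts on each by scalars.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Above $P$, the blow up of $X$ at $p_1,p_2$ is finite and flat over $\Si$. Its fibre is the spectrum of a Gorenstein algebra $\cA$ of length 5, and the trace gives a functional $\tau$ on $\cA$ vanishing on no nonzero ideal. We have $W_P=\{u:\tau(eu)=0\}$ and $c(u)=\tau(u^3)$. The dimension of $\Ann(e)$ is 1 if $P\in\ell_1\cup\ell_2$ and 0 otherwise.

Let $0\ne v\in W_P$. The form $\tau(vu^2)$ on $\cA$ has radical $\Ann(v)$. If $\Ann(v)\subset W_P$, then $\Ann(v)\subset\Ann(e)$, so the rank is $\ge4$ on $\cA$ and $\ge2$ on $W_P$. Otherwise the rank on $W_P$ is $\dim v\cA$. If it is 1, then $\tau(v)\ne0$ and $ev\in\C v$, so $v\in\Ann(e)$.

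(2) The cubic \eqref{generic} determines the five forms $s_i$ up to scalars (Sylvester's pentahedron). Indeed, by the computation above its polars of rank 2 are ten quadrics, each a combination of two of the $s_i^2$. Hence $S$ can be recovered birationally from the family $c_x+c_y$. So a linear $\C^*$-action on $x$, $y$, $A$, $B$ leaving this family invariant lifts to $S$, and is therefore trivial on $\Si$. If $x\mapsto c_x$ had a kernel, rescaling a line in the kernel would contradict this, and the same holds for $y$. The last assertion follows by letting $\C^*$ act on $x$ and $y$ through $\cP$ and $\cQ$.
\end{proof}

\begin{lem}\label{forms}
Set $G:=c_{y^0}$. There are coordinates $a_0,a_1$ on $A$ and $b_0,b_1$ on $B$ such that, with $\mu_i:=a_ib_i$ and up to rescaling $G$, one of the following holds.
\begin{itemize}
\item[I)] $\cP=\langle a_0(\mu_0+(1-\zeta)\mu_1),\ a_1((1+\zeta)\mu_0+\mu_1)\rangle$ and $G=b_0(\mu_0+\mu_1)$.
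\item[II)] $a_1^2b_0\in\cP$ and $G=a_0b_0^2$.
\item[III)] $a_1^2b_1\in\cP$, and $\partial f/\partial b_0$ has rank $\le1$ for every $f\in\cP$. If moreover $G$ is non reduced and $a_1^2b_1$ is the only non reduced member of $\cP$, then $b_1^2$ divides $G$ and $\cP\subset(a_1,b_1)^2$.
\end{itemize}
\end{lem}
\begin{proof}
By Lemma~\ref{rank}, $G\neq0$. Write $w=w_A+b_x$ and $s=s_x+s_B$, with $w_A\in A$ and $s_B\in B^*$ independent of $x$. Lemma~\ref{line} reads
\begin{equation}\label{three}
\partial_{b_x}c_x=s_x^2,\qquad\partial_{w_A}c_x+\partial_{b_x}G=2s_xs_B,\qquad\partial_{w_A}G=s_B^2.
\end{equation}

Assume that $x\mapsto b_x$ has rank 2, and identify $x$ with $b_x$. The first equation gives $c_x=s_x(a)s_b(a)+(x_0b_1-x_1b_0)q(a)$ for a quadratic form $q$. Put $\al(b):=s_b(w_A)$. The symmetric and antisymmetric parts in $x,b$ of the second equation are
$$G=s_b(a)(s_B-\al)(b),\qquad(x_0b_1-x_1b_0)\,\partial_{w_A}q=s_x(a)s_B(b)-s_b(a)s_B(x).$$
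The third equation becomes $\al(s_B-\al)=s_B^2$, so $s_B=\zeta\al\ne0$. Choose coordinates with $w_A=\partial/\partial a_0$ and $s_b(a)=\mu_0+\epsilon\mu_1$, where $\epsilon\in\{0,1\}$. Then $q=-\epsilon\zeta a_0a_1+ta_1^2$. If $\epsilon=1$, we may assume $t=0$ after replacing $a_0,b_1$ by $a_0-ta_1/\zeta$, $b_1+tb_0/\zeta$, and we get I). If $\epsilon=0$, then $t\ne0$ since $\dim\cP=2$, and we get II).

If the rank is $\le1$, then $w_A\ne0$ by Lemma~\ref{line}, say $w_A=\partial/\partial a_0$. If the rank is 0, then \eqref{three} gives $\cP=\langle a_1^2b_0,a_1^2b_1\rangle$ and III) holds. Otherwise let $b_x=x_0\,\partial/\partial b_0$. By \eqref{three}, $s_x=x_0l(a)$ for a linear form $l$, $\partial c_x/\partial b_0=x_0l^2$, and $c_{(0,1)}$ is a multiple of $a_1^2b_1$. It remains to prove the last assertion of III). The form $\Phi:=c_{(1,0)}+G$ satisfies $(\partial/\partial a_0+\partial/\partial b_0)\Phi=(l+s_B)^2$. This determines $\Phi$ up to adding
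$$\Phi_0=a_1b_1\big(k(a_0-b_0)+k'a_1+k''b_1\big).$$
As before, $s_B(\partial/\partial b_0)=\zeta\,l(w_A)$. If this number is nonzero, we may assume $l=a_0$ and $s_B=\zeta b_0$, so that $\Phi=a_0^2b_0+\zeta^2a_0b_0^2+\Phi_0$. Then $G$ is non reduced only if $k=k''=0$, and in that case $a_0^2b_0\in\cP$. If the number is zero, then $l\in\C a_1$, $s_B\in\C b_1$ and $\Phi=l^2b_0+(2ls_B+s_B^2)a_0+\Phi_0\in(a_1,b_1)^2$. The assertion follows.
\end{proof}

\begin{prop}\label{noquadric}
The bicanonical image is not a smooth quadric.
\end{prop}
\begin{proof}
Lemma~\ref{forms} assigns a type to $\cP$. Exchanging the two factors, it also assigns a type to $\cQ$, with $c_{x^0}$ in place of $G$. If $\cP$ has type I), then
$$c_x=b_0\,a_0\big(x_0a_0+(1+\zeta)x_1a_1\big)+b_1\,a_1\big((1-\zeta)x_0a_0+x_1a_1\big).$$
So all the members of $\cP$ are reduced, and only the two given generators are reducible. These and $G$ are eigenvectors for the group $T$ of maps $(a_0,b_0)\mapsto(ta_0,t^{-1}b_0)$, which does not act on $\cP$ by scalars. By Lemma~\ref{rank}, (2), $T$ does not preserve $\cQ$.

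\smallskip\noindent{\bf Case 1:} {\em $\cP$ and $\cQ$ have type I).} Then $c_{x^0}$ is reducible. The bilinear factors of $c_{x^0}$ and $G$ define two conics of $\pp(A)\times\pp(B)$ meeting transversally. The connected subgroup of $PGL(A)\times PGL(B)$ preserving both conics has dimension 1. So, modulo scalars, $T$ is also the group attached to $\cQ$, a contradiction.

\smallskip\noindent{\bf Case 2:} {\em Only one of them, say $\cP$, has type I).} Since $c_{x^0}$ is reduced, $\cQ$ has type III). So it has a member $c_{y^*}=ab^2$, with $a$, $b$ linear, and $y^*\neq y^0$ in $\pp^1$ because $G$ is reduced. The derivative of $G$ along $\ker a$ has rank $\le1$, which forces $a\in\C a_1$. Let $v=(v_0,v_1)$ span $\ker b$. At $(x,y^*)$ we have $\partial_vc=\partial_vc_x$, a binary form with discriminant
$$\big((1+\zeta)v_0x_1+(1-\zeta)v_1x_0\big)^2-4v_0v_1x_0x_1.$$
By Lemma~\ref{rank}, (1), this quadratic form in $x$ vanishes only at $x^0$. Its own discriminant is $16\zeta^2v_0^2v_1^2$, so $v_0v_1=0$. Hence $T$ preserves $\cQ=\langle G,ab^2\rangle$, a contradiction.

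\smallskip\noindent{\bf Case 3:} {\em Neither has type I).} There are non reduced members $a^2b\in\cP$ and $a'b'^2\in\cQ$. The derivatives of their sum along $\ker a$ and $\ker b'$ have rank $\le1$. By Lemma~\ref{rank}, (1), these members are $c_{x^0}$ and $c_{y^0}$, so they are unique. Lemma~\ref{forms} gives $b'\in\C b$, and by symmetry $a'\in\C a$. This excludes type II), so $\cP$ and $\cQ$ are contained in $(a,b)^2$. At any point of $\Si$, the derivatives of $c$ along the plane $\{a=b=0\}$ are then quadratic forms in $a,b$. So one along a nonzero vector has rank $\le1$, contradicting Lemma~\ref{rank}, (1).
\end{proof}

\section{Del Pezzo images: triple covers}\label{triple}

By Propositions~\ref{nocone} and~\ref{noquadric} we are in case (2) of Proposition~\ref{image}. So $H=-K_\Si$, the sheaf $W$ is semistable of slope 0, and $c$ takes values in $\OO_\Si$. Let $\eta\colon Y\to\Si$ be the minimal resolution. Let $R=\bigcup R_P$ be the root system generated by the $-2$-curves, where $P$ runs over the singular points of $\Si$.

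Denote by $\Si_*$ the cubic $x_1x_2x_3=x_0^3$, the quotient of $\pp^2$ by an action of $\Z_3$ with isolated fixed points. It has three $A_2$ points, and each of its lines contains two of them. Its nonzero classes of degree 0 have order 3 and are not Cartier at any singular point.

\begin{lem}\label{pi1}
A finite quotient of $\pi_1(\Si^0)$ has order $\le3$, and order $3$ occurs only for $\Si=\Si_*$.
\end{lem}
\begin{proof}
A quotient of order $k$ gives a del Pezzo surface of degree $kd\le9$, which is $\pp^2$ if equality holds.
\end{proof}

\begin{prop}\label{no3}
One has $m\ne3$.
\end{prop}
\begin{proof}
Assume $m=3$. Then there are $d$ base points, so $d\le4$. The support of $E$ is a disjoint union of chains. Each chain ends with a $-1$-curve mapped isomorphically onto a line, and its other components are contracted. After blowing up $\tS$ we get a morphism $\psi'$ to $Y$. Set $\ga:=2H-\psi'_*K\in\Pic(Y)$. By \eqref{basic}, $\ga H=0$ and $\la:=\psi'_*E\equiv H-2\ga$. The class $2H-\ga$ is nef, and $(2H-\ga)^2\ge3K^2$ by the index theorem. So $\ga^2\ge-d$, and $\ga N\le0$ for every $-2$-curve $N$. If $\ga$ is a root, then $\ga C\le1$ for every $-1$-curve $C$, and so $H-\ga$ is nef.

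Outside a finite subset of $\Si$ we have $\det\psi_*\OO(K)\equiv\det\psi_*\OO+\psi_*K$. The ramification divisor is in $|3K|$, so $2\det\psi_*\OO\equiv-3\psi_*K$. Since $\det\psi_*\OO(K)=\det W-H$, we get
\begin{equation}\label{det}
\ga=2\det W\quad\text{in }\Cl(\Si).
\end{equation}

\noindent{\bf Step 1:} {\em If $d=3$, then $\ga=0$ and $\Si\ne\Si_*$.}

If $\ga\ne0$, it is a root and $\la(H-\ga)=-1$, which is absurd. So $\ga=0$, and every curve contracted to a singular point of $\Si$ has $K$-degree 0. By Lemma~\ref{fixed}, such a curve is contained in $E$ or disjoint from it. Let $E'\subset E$ be a $-1$-curve and $p\in E'$ a point above a singular point of $\Si$. If $\psi$ were finite at $p$, it would lift locally to the uniformizing cover $\C^2$ of the singularity. Its differential at $p$ would then be zero, although $\psi|_{E'}$ is an embedding. So $p$ lies on another component of $E$. There is at most one such point on $E'$, hence $\Si\neq\Si_*$.

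\smallskip\noindent{\bf Step 2:} {\em $W=\OO(D_1)\oplus\OO(D_2)$, with $D_2=-2D_1\neq0$, and $c(t,t,\cdot)=0$ for $t\in\OO(D_2)$.}

The discriminant of the binary cubic $c$ is a section of a rank 1 sheaf of degree 0. So it vanishes identically or nowhere on $\Si^0$. In the latter case $W|_{\Si^0}$ is flat, with finite monodromy group fixing $c$. This group has no nonzero fixed vector, since $H^0(W)=0$, and it does not contain $-1$. This contradicts Lemma~\ref{pi1} and Step 1.

By \eqref{generic}, $c$ is not a cube, so generically $c=x^2y$. The factors $x$, $y$ define rank 1 quotients of $W$, of classes $D_1$, $D_2$, and $c$ gives a nonzero map $\OO(2D_1+D_2)\to\OO$. By semistability $D_iH\ge0$. Hence $D_iH=0$ and $2D_1+D_2=0$, and $W\to\OO(D_1)\oplus\OO(D_2)$ is an isomorphism for degree reasons. Finally $D_2\ne0$, as $H^0(W)=0$.

By \eqref{det}, $\ga=D_2\ne0$ in $\Cl(\Si)$. So $d=4$ by Step 1.

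\smallskip\noindent{\bf Step 3:} {\em $\psi(E)$ consists of four distinct lines.}

Under the trace pairing, the annihilator of $W$ in $\psi_*\OO(2K)$ is generically spanned by $e$. So, if $t$ is the inclusion of $\OO(D_2)$, we have $t^2=e\,\psi^*f$ for a rational section $f$ of $H-2D_2$. Let $k$ be the order of $f$ along a prime divisor $\De$. As $\OO(D_2)$ is saturated in $\psi_*\OO(K)$, we have $k\le1$. If $\De\not\subset\psi(E)$, then $k$ is even, because $\psi$ has odd degree. Since the divisor of $f$ has degree 4, the claim follows.

\smallskip\noindent{\bf Step 4:} {\em Conclusion.}

Let $\la_1,\dots,\la_4\le\la$ be the strict transforms of these lines. If $\ga^2=-4$, then $\la(2H-\ga)=0$. So the $\la_i$ are orthogonal to a nef and big class, hence disjoint, and $\ga\la_i=2$. The class $\sum\la_i-H\in H^\perp$ then has square $-8$ and product 8 with $\ga$, against the index theorem. So $\ga$ is a root and $\la(H-\ga)=0$. Again the $\la_i$ are disjoint, now with $\ga\la_i=1$, and the index theorem gives $\sum\la_i\equiv H-2\ga$.

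Contracting the $\la_i$ thus gives a surface with $K^2=8$ and even intersection form. Let $f_1,f_2$ be the isotropic basis of its Picard group with $\ga=f_1+f_2-\sum\la_i$. A $-2$-curve has nonnegative product with each $\la_i$, and $\ga\notin R$. So its class is $\pm(f_1-f_2)$ or $f_j-\la_a-\la_b$. In particular each $\la_i$ meets at most two $-2$-curves.

Since $\ga=-2D_1$ in $\Cl(\Si)$, there is a set $J$ of $-2$-curves such that $\ga+\sum_{N\in J}N$ is divisible by 2. Each $\la_i$ meets an odd number of curves of $J$, hence exactly one. So, after renumbering, $J$ consists of $N=f_j-\la_1-\la_2$, $N'=f_k-\la_3-\la_4$ and possibly $\pm(f_1-f_2)$. If $j\ne k$, then $\ga=N+N'$. If $j=k$, then $\ga-N-N'=\pm(f_1-f_2)$, and by parity $J$ contains this class up to sign. In both cases $\ga=0$ in $\Cl(\Si)$, a contradiction.
\end{proof}

\section{Del Pezzo images: quadruple covers}\label{quadruple}

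We now know that $m=4$ and $\delta=d$. So $|2K|$ is free, $\fie\colon X\to\Si$ is finite and $\fie_*\omega_X=W\oplus\omega_\Si$.

Call a representative $\al\in\Pic(Y)$ of a class $D\in\Cl(\Si)$ {\em short} if $|\al r|\le1$ for all $r\in R$. By the theory of minuscule weights, the short representatives form one orbit of the Weyl group of $R$, and $D$ is Cartier at $P$ if and only if they are orthogonal to $R_P$.

\begin{lem}\label{root}
On any del Pezzo surface, let $D$ be a class of degree $0$ with $\chi(\OO(D))=0$. Then the short representatives of $D$ are roots. In particular $D^2\ge-2$.
\end{lem}
\begin{proof}
Let $\al$ be the short representative that is nonnegative on the $-2$-curves. Then $R\eta_*\OO(\al)=\OO(D)$ by \cite{AV}, so $1+\al^2/2=0$.
\end{proof}

\begin{prop}\label{split}
One has $\Si\ne\Si_*$ and $W=\bigoplus_{j=1}^3\OO(D_j)$, with $D_j\ne0$, $D_jH=0$ and $D_1+D_2+D_3=0$. In the corresponding coordinates, $c=xyz$.
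\end{prop}
\begin{proof}
{\bf Step 1:} {\em If $\Si=\Si_*$, then $W$ is not a sum of rank $1$ sheaves.}

Otherwise the summands have order 3. Let $P$ be a singular point. The cube of a local section of a summand is a section of $3K_X$ times a function vanishing at $P$. So all the local sections of $W$ vanish at the points above $P$, and there $\omega_X$ is generated by $\omega_\Si$. Hence $\fie$ is \'etale over a punctured neighbourhood of $P$. As the local fundamental group is $\Z_3$, some branch has degree 1. Take the pull back of a generator of $\omega_\Si$ on this branch, and $-1/3$ times this pull back on the others. We get a section of $W$ that does not vanish above $P$, a contradiction.

\smallskip\noindent{\bf Step 2:} {\em The cubic $c$ determines a triangle $c_0$ at every point of $\Si^0$.}

The Aronhold invariants $I_4$, $I_6$ and the discriminant of $c$ are sections of powers of $\det W$. So each of them vanishes identically or nowhere on $\Si^0$. The invariant $I_4$ vanishes on sums of three cubes, so on \eqref{generic} it is a multiple of $\kappa_1\kappa_2\kappa_3\kappa_4$. The multiple is nonzero, since $xyz$ is a sum of four cubes in general position and $I_4(xyz)\ne0$.

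If the discriminant is nonzero, then the cubics are smooth with constant $j$-invariant. So $W|_{\Si^0}$ is flat, with finite monodromy group fixing $c$ and no nonzero vector. This group does not contain $-1$, so it has order 3 by Lemma~\ref{pi1}, contradicting Step 1.

Hence at every point $c$ is singular with $I_4\ne0$. It can thus be written as $xyz+ax^3+by^3$, and then $6c+\Hess(c)=8xyz$. Normalize $I_4$ and $I_6$ to be 1 on these forms. Then
$$c_0:=\tfrac18\big(6c+(I_4/I_6)\Hess(c)\big)$$
is a cubic form with values in $\OO_{\Si^0}$, and it is everywhere a triangle.

\smallskip\noindent{\bf Step 3:} {\em The monodromy on the vertices of $c_0$ is trivial.}

If it has order 3, then $W$ is the direct image of $\OO_{\pp^2}$ under $\pp^2\to\Si_*$, contradicting $H^0(W)=0$. Suppose that it has order 2, and let $\pi\colon\Si'\to\Si$ be the double cover, with involution $\iota$. Then $W=\OO(D)\oplus\pi_*\OO(D')$, and $c_0$ gives $D=-\pi_*D'$. Both summands have degree 0 and no cohomology. By Lemma~\ref{root}, $(D'+\iota D')^2=2D^2\ge-4$, and $D'$ is represented by a root $\al$.

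The surface $\Si'$ has degree 6 or 8. So the irreducible component of its root system containing $\al$ is $A_1$ or $A_2$. Since $\iota$ acts through the Weyl group, it acts on this component trivially or as a reflection. If the component contains a $-2$-curve, then it is $A_2$ and the curve is unique, because $D'\ne0$. In that case $\iota$ acts trivially and $(D'+\iota D')^2=-6$, which is excluded. So $D'$ is Cartier and $(\al+\iota\al)^2\in\{-8,-6,0\}$. Only 0 is possible, so $D$ is numerically trivial. It is also Cartier, being the norm of $-D'$. Hence $D=0$, contradicting $H^0(W)=0$.

\smallskip
The vertices now split $W$ as required, and $\Si\ne\Si_*$ by Step 1. The form $c-c_0$ is a combination of $x^3,y^3,z^3$ with coefficients in the spaces $H^0(-3D_j)$. These vanish, since by Lemma~\ref{pi1} no class has order 3.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
It remains to show that $\fie$ is a $\Z_2^2$-cover. Let $v_j$ be the section of $K_X-\fie^*D_j$ given by the $j$-th summand. Since $c(v_j,v_j,\cdot)=0$, the square $v_j^2$ lies in the annihilator $\OO(H)\subset\fie_*\OO(2K_X)$ of $W$. So $v_j^2=b_j\in H^0(\Si,H-2D_j)$. By \eqref{generic}, the ratios of the $v_j$ separate the points of a general fibre. Hence, in a rational trivialization, $\C(X)=\C(\Si)(\sqrt{b_1/b_3},\sqrt{b_2/b_3})$.
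\end{proof}

The $\OO(D_j)$ are the nontrivial eigensheaves of $\fie_*\omega_X$. Therefore
\begin{equation}\label{cover}
X=\Spec\Big(\OO_\Si\oplus\bigoplus_j\OO(-H-D_j)\Big),
\end{equation}
where the generators $w_j=v_kv_l$ satisfy $w_j^2=b_kb_l$ and $w_kw_l=b_jw_j$, for $\{j,k,l\}=\{1,2,3\}$. The invariant section $v_1v_2v_3$ is the pull back of a generator of $\omega_\Si(H)$, so it defines the ramification divisor. Thus, setting $B_j:=\{b_j=0\}$, the divisor $B_1+B_2+B_3$ is the reduced branch divisor.

\begin{lem}\label{local}
At a singular point $P$ of $\Si$ one of the following holds:
\begin{enumerate}
\item for some $j$, the class $D_j$ is Cartier at $P$ and $P\notin B_j$; then $P$ is of type $A$;
\item $P$ is of type $D_4$ and the $D_j$ generate its local class group.
\end{enumerate}
\end{lem}
\begin{proof}
At a point above $P$, the sheaf $\omega_X$ is generated by a local section of some $\OO(D_j)$ or of $\omega_\Si$. In the first case, squaring the section shows that $D_j$ is Cartier and $P\notin B_j$. In the second case $P$ lies on no $B_j$, so all the $2D_j$ are Cartier. If no $D_j$ is Cartier, they generate $\Z_2^2$, and among the subsystems of $E_6$ this forces $R_P=D_4$. If some $D_j$ is Cartier, then $R_P$ is orthogonal to a root of $E_6$, so $R_P\subset A_5$.
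\end{proof}

\section{The surfaces with $p_g=0$ and bicanonical map of degree 4}\label{families}

We keep the notation of the previous section. We say that $X$ is {\em good} if every singular point $P$ of $\Si$ is of type $A$ and the $D_j$ generate its local class group. Then exactly one $D_j$ is Cartier at $P$, and $P\notin B_j$. We call $j$ the {\em index} of $P$.

\begin{lem}\label{deform}
One has $H^1(\OO(B_j))=0$, and $X$ is a limit of good surfaces.
\end{lem}
\begin{proof}
The vanishing follows from the sequence $0\to\OO\to\OO(B_j)\to\omega_{B_j}(H)\to0$, as $B_j$ is reduced. Write each singularity as $U/G$, where $G$ is dual to the subgroup of the local class group generated by the $D_j$. By Lemma~\ref{local}, either $U=\{uv=z^k\}$ and $G$ is cyclic with weights $(1,-1,0)$, or $U=\{u^2+v^2+z^2=0\}$ and $G=\Z_2^2$ acts by even sign changes. Adding a constant to the equation smooths $U$ equivariantly, and the stabilizers on the smoothing are cyclic.

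These local deformations are induced by a deformation $\Si_t$ of $\Si$ (\cite[Prop. 3.1]{HP}). The $D_j$ are line bundles on the orbifold with charts $U/G$, and they extend to the family because $H^2(\OO_\Si)=0$. The sections $b_j$ extend by the vanishing above. So \eqref{cover} defines a flat deformation $X_t$ of $X$. As $2K_{X_t}$ is the pull back of $-K_{\Si_t}$ and both have $d+1$ sections, $X_t\to\Si_t$ is the bicanonical map. By construction $X_t$ is good for small $t\ne0$.
\end{proof}

Choose short representatives $\al_1$, $\al_2$ of $D_1$, $D_2$ that are respectively nonnegative and nonpositive on the $-2$-curves. Then $\al_3:=-\al_1-\al_2$ is a short representative of $D_3$. By Lemma~\ref{root} the $\al_j$ are roots spanning a system $A_2$, so $d\le6$. All such systems are conjugate under the Weyl group. Hence there is a standard basis $h,e_1,\dots,e_{9-d}$ of the lattice $\Pic(Y)$, with $H=3h-\sum e_i$, such that
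$$\al_j=e_{j+1}-e_{j+2}\qquad(j\in\Z_3).$$

\begin{prop}\label{config}
If $X$ is good, then the singularities of $\Si$ are $n$ nodes. Up to renumbering the $D_j$ and changing the basis, the roots in $R$ are, up to sign:
\begin{enumerate}
\item $n=0$, $d=4,5,6$: none;
\item $n=1$, $d=4$: $h-e_1-e_4-e_5$;
\item $n=3$, $d=3$: $h-e_1-e_4-e_5$, $h-e_2-e_4-e_6$, $h-e_3-e_5-e_6$;
\item $n=4$, $d=3,4$: $e_1-e_4$, $e_2-e_5$, $h-e_1-e_3-e_4$, $h-e_2-e_3-e_5$.
\end{enumerate}
\end{prop}
\begin{proof}
Set $\theta_1:=0$, $\theta_2:=h-e_1-e_2-e_3$ and $\theta_3:=e_4+e_5+e_6-h$. Up to sign, the roots of $E_6$ that are neither in $\langle\al_1,\al_2\rangle$ nor orthogonal to it are
$$r(j,u,a):=e_j-e_a+\theta_u,\qquad j,u\in\{1,2,3\},\quad a\in\{4,5,6\}.$$
The products of $r(j,u,a)$ with $\al_j,\al_{j+1},\al_{j-1}$ are $0,1,-1$, and
$$r(j,u,a)\,r(j',u',a')=1-\delta_{jj'}-\delta_{uu'}-\delta_{aa'}.$$
We call $j$ the index of the root and regard $(u,a)$ as a cell of a $3\times3$ grid. For $d=3$ all the cells occur in $\Pic(Y)$. For $d=4$ the cells are those of $\{1,2\}\times\{4,5\}$ and $(3,6)$. For $d=5$ they are $(1,4)$ and $(2,4)$, and for $d=6$ there are none.

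Let $\Psi$ be the set of these roots that lie in $R$. Each $R_P$ is spanned by $R_P\cap\Psi$, whose elements have the index of $P$. So two elements of $\Psi$ of different indices are orthogonal. This means that their cells are {\em adjacent}, namely distinct and in the same row or column.

\smallskip\noindent{\bf Step 1:} {\em If $r=r(j,u,a)\in\Psi$ and $a\le9-d$, then $\Psi$ contains a root $r'$ of the form $r(j+1,u,a')$ or $r(j-1,u',a)$.}

Let $r\in R_P$ and $M:=h-e_{j+1}-e_a$. This class is effective, and its image is a line $\ell$. Since $M^2=-1$ and $Mr=-1$, the line passes through $P$. Indeed, otherwise $M$ would be the orthogonal sum of a class of degree 1, whose square is $\le-1$, and a nonzero cycle above $P$. So $\ell\not\subset B_j$, which gives $D_j\ell\le1/2$, while $\al_jM=1$. Now $\eta^*D_j$ is the projection of $\al_j$ to $R^\perp$, so it equals $\al_j+\sum_{r'\in R}k_{r'}(\al_jr')r'$ with all $k_{r'}>0$. Hence $(\al_jr')(Mr')<0$ for some $r'=r(j',u',a')\in\Psi$. As $Mr'=\delta_{j+1,j'}-\delta_{aa'}$, either $j'=j+1$ and $a'\neq a$, or $j'=j-1$ and $a'=a$. In the first case $u'=u$ by adjacency.

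\smallskip\noindent{\bf Step 2:} {\em The possibilities for $\Psi$.}

If $\Psi$ is empty, then $\Si$ is smooth and $H-\al_1$ is nef. Since $B_1(H-\al_1)=d-4$, we get (1). Suppose that $d=4$ and $\Psi$ contains a root $r(j,3,6)$. Its cell is adjacent to no other available cell, so all of $\Psi$ has index $j$. By Step 1 there is no other root, and we get (2).

Otherwise Step 1 gives an arrow $r\to r'$ starting from every $r\in\Psi$. One cannot have both $r\to r'$ and $r'\to r$, so there is a cycle of length $\ge3$. Two adjacent cells have exactly one common adjacent cell, the third one of their line. Two distinct non adjacent cells have exactly two. So, if all three indices occur, $\Psi$ consists of three roots whose cells fill a row or a column, and $d=3$. If only two indices occur, each occurs at least twice. Then $\Psi$ consists of four roots whose cells are the corners of a rectangle, with equal indices at opposite corners, and $d\le4$. In all cases the elements of $\Psi$ are orthogonal, so the singular points are nodes.

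\smallskip\noindent{\bf Step 3:} {\em Normalization.}

The stabilizer of the $\al_j$ in the Weyl group permutes the rows and the columns independently: it is $S_3\times S_3$ for $d=3$ and $S_2\times S_2$ for $d=4$. We may also permute the indices cyclically. For $d=3$, the isometry of $E_6$ that transposes the grid fixes the $\al_j$ and is not in this stabilizer. So it is not in the Weyl group, and its negative is. Composing the latter with the exchange of $e_2$ and $e_3$, we obtain an element that permutes the $\al_j$ and interchanges rows and columns. Hence the two remaining configurations can be taken to be (3) and (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Fix one of the seven pairs $(d,n)$ of Proposition~\ref{config}. Reflections in $R$ act trivially on $\Cl(\Si)$, so we may assume that the listed roots are the $-2$-curves. As they are positive roots for the basis $h,e_i$, this basis comes from a birational morphism $Y\to\pp^2$ (\cite[\S8.2]{Do}). The configurations of $9-d$ points with the prescribed collinearities and infinitely near points form an irreducible family of dimension $18-2d-n$.

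Let $k_j$ be the number of nodes where $D_j$ is not Cartier, so that $D_j^2=-2+k_j/2$ and $\sum k_j=2n$. By Lemma~\ref{deform} and Riemann--Roch, $\dim|B_j|=d-4+k_j$. The condition that \eqref{cover} have rational double points is open, and $X$ determines the data up to projectivities and finitely many choices. So the good surfaces of type $(d,n)$, if there are any, have irreducible closure $\mathcal M_{d,n}$ in the moduli space, of dimension
$$(18-2d-n)-8+(3d-12+2n)=d-2+n.$$
By Lemma~\ref{deform} these seven sets cover the locus $\deg\fie=4$. Conversely, automorphisms of canonical models specialize. So every surface in $\mathcal M_{d,n}$ has a faithful $\Z_2^2$-action which is trivial on $H^0(2K)$, and $\deg\fie=4$ by Theorem~\ref{main1}.

The seven families in the statement are irreducible, have the stated dimensions and have bicanonical map of degree 4. The first six are dense in irreducible components of the moduli space (\cite{MP2}, \cite{BC1}, \cite{BC2}, \cite{BC3}). So the closure of each is one of the $\mathcal M_{d,n}$, and its dimension determines $n$. The last one has dimension 5 by \cite[\S7]{MP5}, so it is dense in $\mathcal M_{3,4}$.
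\end{proof}

\begin{proof}[Proof of Corollary~\ref{regular}]
By the main theorem of \cite{Bo}, a surface with no pencil of genus 2 is a Du Val double plane if and only if $\fie$ factors through a map of degree 2 onto a rational surface. For $p_g\ge1$ the statement is known (\cite{Bo}, \cite{X3}), and for $p_g=0$ and $\deg\fie=2$ it follows from \cite{Bo}, \cite{MP3} and \cite{MP5}. By Theorem~\ref{main1}, the only other case is $p_g=0$ and $\deg\fie=4$. By Lemma~\ref{pi1} and Proposition~\ref{split}, some $D_j$ is not a torsion class. The canonical class of the intermediate double cover $\Spec(\OO_\Si\oplus\OO(-H-D_j))$ is the pull back of $D_j$. It has degree 0 and is not torsion, so no multiple of it is effective. This regular surface is therefore rational, and $S$ is a Du Val double plane.
\end{proof}

\end{document}
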